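\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\operatorname{Diff}}
\newcommand{\Dc}{\operatorname{Diff}_c}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[A short proof of Hurtado's continuity theorem]{A short proof of the continuity of homomorphisms between diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hurtado proved that every abstract homomorphism $\Dc(M)\to\Dc(N)$ between groups of $C^\infty$ diffeomorphisms is weakly continuous. We give a short proof, based on the pigeonhole principle and two commutator identities. The results we quote are the simplicity of $\Dc(M)$ and the analytic graph theorem for Polish groups. The proof also applies to homomorphisms $\Dc^r(M)\to\Dc^s(N)$ with $r,s\geq 1$ and $r\neq\dim(M)+1$.
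\end{abstract}

\maketitle

\section{Introduction}\label{intro}

For a $C^\infty$ manifold $M$, write $\Dc(M)$ for the group of $C^\infty$ diffeomorphisms that can be joined to the identity by a compactly supported isotopy. The basic algebraic fact about this group is due to Thurston \cite{T}, building on work of Epstein, Herman and Mather (see \cite[Chapter 2]{B}):
\begin{equation}\label{simple}
\text{if $M$ is connected and $\dim(M)\geq 1$, then $\Dc(M)$ is simple.}
\end{equation}

The group $\Dc(M)$ acts on many manifolds besides $M$, such as those containing $M$ as an open set, or the bundle of tangent directions of $M$. All these actions are continuous in the following sense.

\begin{definition}
Given a compact set $K\subseteq M$, let $\D_K(M)$ consist of the elements of $\Dc(M)$ with support in $K$. A homomorphism $\Phi:\Dc(M)\to\Dc(N)$ is \emph{weakly continuous} if it is continuous on each $\D_K(M)$, both groups carrying the weak $C^\infty$ topology.
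\end{definition}

For closed $M$ this is ordinary continuity. Our purpose is to give a new proof of the main theorem of \cite{H}.

\begin{theorem}[Hurtado {\cite[Theorem 1.2]{H}}]\label{main}
For any two $C^\infty$ manifolds $M$ and $N$, every group homomorphism $\Phi:\Dc(M)\to\Dc(N)$ is weakly continuous.
\end{theorem}

The dimensions are arbitrary, and neither manifold needs to be compact. Hurtado used this theorem to answer a question of Ghys, showing that a non-trivial $\Phi$ forces $\dim(M)\leq\dim(N)$.

The only earlier proof we know of is the original one. It starts from a distortion theorem of Militon \cite{Mil}, which rests on KAM theory, and deduces bounds on derivatives of all orders. Averaging Riemannian metrics then shows that a discontinuity of $\Phi$ would produce a non-trivial isometry of $N$. This isometry is ruled out by an induction on $\dim(N)$, which involves quotients, blow-ups, a gluing theorem for actions and a smoothness theorem of Montgomery and Zippin. The proof below uses none of these. It shares the use of \eqref{simple} with \cite{H}, and the one tool that it adds is a textbook graph theorem (Theorem \ref{graph}).

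Since we only look at first derivatives on $N$, the same proof gives a statement in finite regularity. This problem is raised in \cite[Section 6.2]{H} and is described as open in the introduction of \cite{CM1}.

\begin{theorem}\label{finite}
Let $M$ and $N$ be $C^\infty$ manifolds and let $r,s\in\{1,2,\dots,\infty\}$ with $r\neq\dim(M)+1$. Every homomorphism $\Dc^r(M)\to\Dc^s(N)$ is weakly continuous with respect to the $C^r$ and $C^s$ topologies.
\end{theorem}

\subsection{Ingredients and main idea of the proof}

Suppose that $t\in\Dc(M)$ moves a ball $B$ off itself, and consider the commutators $[f,t]$ with $f$ supported in $B$. The proof has three steps.
\begin{enumerate}
\item[(a)] By the pigeonhole principle, one can choose $B$ and $t$ so that $\Phi([f,t])$ lies in a fixed $C^1$ neighborhood of the identity for all $f$ near the identity.
\item[(b)] Since $[f,t]^k=[f^k,t]$, this single bound forces $\Phi([f,t])$ to depend continuously on $f$, at least pointwise on $N$.
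\item[(c)] By \eqref{simple}, these commutators and countably many other elements generate $\Dc(M)$. So the graph of $\Phi$ is an analytic set, and the graph theorem gives continuity in the $C^\infty$ topology.
\end{enumerate}
In (c) we need no control on the number or the size of the factors in a product of generators. This is why the purely algebraic statement \eqref{simple} is enough.

Each step has antecedents. Step (a) is a variant of the argument with infinitely many disjoint supports and a commutator that Rosendal--Solecki \cite{RS}, Rosendal \cite{R} and Mann \cite{M} used for homeomorphism groups. Closest to our setting, Chen and Mann \cite{CM2} adapted that argument to show that $\Dc^r(M)$ has no proper subgroup of countable index when $r\neq\dim(M)+1$. The estimate in (b) is the classical reason that groups of $C^1$ diffeomorphisms have no small subgroups (compare \cite[Chapter 5]{MZ}). Rosendal and Suarez \cite[Section 2]{RSu} explain how, through the closed graph theorem, either the absence of small subgroups or pointwise continuity yields a criterion for continuity. Commutators with a displacing element are a standard device in proofs of simplicity \cite{E,B}, and analytic sets were used by Kallman \cite{Ka} to prove the uniqueness of Polish topologies on transformation groups. What we add is the observation that the one map $f\mapsto[f,t]$ lets these ideas work together.

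\subsection{Outline}

Section \ref{technique} contains steps (a) and (b). Section \ref{proof} contains step (c) and completes the proof of Theorem \ref{main}. Theorem \ref{finite} is proved in Section \ref{remarks}.

\section{Main technique}\label{technique}

\subsection{Notation}\label{notation}

Manifolds are Hausdorff, second countable and without boundary. We fix a homomorphism $\Phi:\Dc(M)\to\Dc(N)$ and assume that $m=\dim(M)\geq 1$, as otherwise $\Dc(M)$ is trivial. We write $[f,g]=fgf^{-1}g^{-1}$. A \emph{ball} is a closed ball of positive radius in a chart, and $t$ \emph{displaces} a ball $B$ if $t(B)\cap B=\emptyset$.

With the weak topology, the group $\D(M)$ of all diffeomorphisms is a Polish group, that is, a separable and completely metrizable topological group. For $K$ compact, the diffeomorphisms equal to the identity outside $K$ form a closed subgroup. Those among them that are $C^1$ close to the identity are isotopic to it along short geodesics, with support in $K$. Thus $\D_K(M)$ is an open, and hence closed, subgroup of this closed subgroup. In particular it is closed in $\D(M)$ and Polish.

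The goal of this section is the following lemma.

\begin{lemma}\label{key}
There exist a ball $B\subset M$ and an element $t\in\Dc(M)$ displacing $B$ such that, for every $x\in N$, the map
\[
\D_B(M)\to N,\qquad f\mapsto\Phi([f,t])(x)
\]
is continuous.
\end{lemma}

\subsection{Motivating example}

Let $\phi:\R\to\R$ be additive, and suppose that $|\phi|\leq 1$ on $(-\epsilon,\epsilon)$. For $|x|<\epsilon/k$ we get $|\phi(x)|=|\phi(kx)|/k\leq 1/k$, so $\phi$ is continuous at $0$. The only property of $\phi$ used here, apart from the bound, is $\phi(kx)=k\phi(x)$. The map $f\mapsto\Phi([f,t])$ need not be a homomorphism, but it does respect powers, and we will treat it in the same way.

\subsection{A norm for diffeomorphisms}

Embed $N$ in some $\R^d$ and use the Euclidean distance on it. For $h\in\Dc(N)$ define $u_h:N\to\R^d$ by $u_h(x)=h(x)-x$, and put
\[
\|h\|=\sup|u_h|+\operatorname{Lip}(u_h),
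\]
where $\operatorname{Lip}$ denotes the Lipschitz constant. Call $h$ \emph{small} if $\|h\|$ and $\|h^{-1}\|$ are both at most $1/10$.

\begin{lemma}\label{norm}
The following hold in $\Dc(N)$.
\begin{enumerate}
\item[(i)] If $h$ is a product of four small elements, then $\|h\|\leq 1/2$.
\item[(ii)] If $\|h^j\|\leq 1/2$ for $1\leq j\leq k$, then $\sup|u_h|\leq 1/k$.
\item[(iii)] For every family $(h_i)_{i\in I}$ with $I$ uncountable, there are indices $i\neq j$ such that $h_ih_j^{-1}$ is small.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) From $u_{gh}=u_g\circ h+u_h$ and $\operatorname{Lip}(h)\leq 1+\|h\|$ we get
\[
1+\|gh\|\leq(1+\|g\|)(1+\|h\|).
\]
It remains to note that $(11/10)^4<3/2$.

(ii) Fix $x\in N$ and let $v=h(x)-x$. For $0\leq j<k$, the vector
\[
h^{j+1}(x)-h^j(x)=v+u_{h^j}(h(x))-u_{h^j}(x)
\]
is within $|v|/2$ of $v$. Summing over $j$ gives $k|v|/2\leq|h^k(x)-x|\leq 1/2$.

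(iii) Since $N$ is exhausted by a sequence of compact sets, we can pass to an uncountable subfamily lying in $\D_L(N)$ for one compact set $L$. This group is second countable, so there is an index $j$ such that every neighborhood of $h_j$ contains some $h_i$ with $i\neq j$. It is therefore enough to check that $\|h\|\to 0$ as $h\to\Id$ in $\D_L(N)$.

Let $\pi:T\to N$ be the retraction of an open tubular neighborhood $T\subseteq\R^d$, and let $\chi$ be a smooth function with compact support in $T$ that equals $1$ on $L$. For $h\in\D_L(N)$, the map $\chi\cdot(u_h\circ\pi)$ extends $u_h$ to all of $\R^d$. As $h\to\Id$, this extension and its first derivative tend uniformly to $0$. By the mean value inequality, $\|h\|\to 0$.
\end{proof}

\subsection{Proof of Lemma \ref{key}}

We first obtain the bound that the motivating example calls for.

\begin{lemma}\label{bound}
There exist a ball $B\subset M$, an element $t\in\Dc(M)$ displacing $B$, and a neighborhood $U$ of $\Id$ in $\D_B(M)$ such that $\|\Phi([f,t])\|\leq 1/2$ for all $f\in U$.
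\end{lemma}

\begin{proof}
Identify an open subset of $M$ with $\R^m$, and choose pairwise disjoint balls $B_1',B_2',\dots$ inside its unit ball. Each group $\D_{B_n'}(M)$ is uncountable. Applying Lemma \ref{norm}(iii) to the family $(\Phi(g))$ indexed by this group, we find $t_n\neq\Id$ in $\D_{B_n'}(M)$ such that $\Phi(t_n)$ is small. Choose a ball $B_n\subset B_n'$ displaced by $t_n$.

Suppose that the lemma fails for every pair $(B_n,t_n)$. Then for each $n$ there is $f_n\in\D_{B_n}(M)$ with
\begin{equation}\label{bad}
\|\Phi([f_n,t_n])\|>1/2,
\end{equation}
and so close to the identity that the derivatives of $f_n-\Id$ of orders $0,\dots,n$ have norm at most $4^{-n}$ everywhere. For each set $A$ of positive integers, define a map of $\R^m$ by
\[
F_A=\Id+\sum_{n\in A}(f_n-\Id).
\]
The series converges uniformly with all its derivatives. Its sum vanishes outside the unit ball and has first derivative of norm at most $1/3$. So the straight line from $\Id$ to $F_A$ is a compactly supported isotopy, and extending by the identity we have $F_A\in\Dc(M)$. On $B_n'$, the map $F_A$ equals $f_n$ if $n\in A$ and equals the identity otherwise.

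There are uncountably many sets $A$. By Lemma \ref{norm}(iii) again, there are $A\neq A'$ such that $F=F_AF_{A'}^{-1}$ has small image under $\Phi$. Inverses of small elements are small, so after exchanging $A$ and $A'$ if necessary we can pick $n\in A\setminus A'$. Then $F$ agrees with $f_n$ on $B_n'$, which contains the support of $t_n$. Hence $Ft_nF^{-1}=f_nt_nf_n^{-1}$, and
\[
\Phi([f_n,t_n])=\Phi(F)\,\Phi(t_n)\,\Phi(F)^{-1}\,\Phi(t_n)^{-1}
\]
is a product of four small elements. By Lemma \ref{norm}(i), this contradicts \eqref{bad}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Take $B$, $t$ and $U$ from Lemma \ref{bound}. For $g\in\D_B(M)$, the two factors of $[g,t]=g\cdot(tg^{-1}t^{-1})$ have disjoint supports. They commute, and so
\begin{equation}\label{power}
[g,t]^j=[g^j,t]\qquad\text{for all }j\geq 1.
\end{equation}

Let $f_n\to f$ in $\D_B(M)$, and put $g_n=f^{-1}f_n$ and $h_n=\Phi([g_n,t])$. Fix $k\geq 1$. Since $g_n\to\Id$, for large $n$ the powers $g_n,\dots,g_n^k$ all lie in $U$. By \eqref{power} we then have $\|h_n^j\|\leq 1/2$ for $1\leq j\leq k$, and Lemma \ref{norm}(ii) gives $\sup|u_{h_n}|\leq 1/k$. Thus $h_n\to\Id$ uniformly. Finally, $[f_n,t]=f\,[g_n,t]\,tf^{-1}t^{-1}$, so
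\[
\Phi([f_n,t])=\Phi(f)\circ h_n\circ\Phi(tf^{-1}t^{-1})
\]
converges pointwise to $\Phi(f)\circ\Phi(tf^{-1}t^{-1})=\Phi([f,t])$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

A subset of a Polish space is \emph{analytic} if it is a continuous image of a Polish space. Open sets, closed sets and countable sets are analytic. So are continuous images, finite products, countable unions and countable intersections of analytic sets \cite[Section 14.A]{K}. We will use the following classical theorem.

\begin{theorem}[Analytic graph theorem]\label{graph}
A homomorphism $\phi:G\to H$ between Polish groups is continuous if its graph is an analytic subset of $G\times H$.
\end{theorem}

Indeed, for $O\subseteq H$ open, $\phi^{-1}(O)$ is the projection of the intersection of the graph with $G\times O$. It is therefore analytic, and analytic sets have the Baire property \cite[Theorem 21.6]{K}. A homomorphism between Polish groups for which preimages of open sets have the Baire property is continuous, by the theorem of Banach and Pettis \cite[Theorem 9.10]{K}.

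The next lemma is the one place where we use \eqref{simple}.

\begin{lemma}\label{generate}
Let $M$ be connected, let $t\in\Dc(M)$ displace a ball $B$, and let $Q$ be a dense subset of $\Dc(M)$. Then $\Dc(M)$ is generated by $Q$ together with the commutators $[f,t]$, $f\in\D_B(M)$.
\end{lemma}

\begin{proof}
Let $E$ be the subgroup that they generate. Given $a,b\in\D_B(M)$, put $a'=tat^{-1}$ and $b'=tbt^{-1}$. These are supported in $t(B)$, so each of them commutes with $a$ and with $b$. Hence
\begin{equation}\label{comm}
[a,t]\,[b,t]\,[(ba)^{-1},t]=(a\,a'^{-1})(b\,b'^{-1})(a^{-1}b^{-1}\,b'a')=[a,b],
\end{equation}
and so $[a,b]\in E$.

Now fix non-commuting $a,b\in\D_B(M)$ supported in a compact set $C\subset\operatorname{int}(B)$, and let $g\in\Dc(M)$. The set of $q\in\Dc(M)$ with $q(g(C))\subset\operatorname{int}(B)$ is open and contains $g^{-1}$, so it contains some $q\in Q$. The conjugates of $a$ and $b$ by $qg$ lie in $\D_B(M)$. By \eqref{comm}, their commutator $qg[a,b]g^{-1}q^{-1}$ lies in $E$, and therefore so does $g[a,b]g^{-1}$. Thus $E$ contains every conjugate of $[a,b]\neq\Id$, and $E=\Dc(M)$ by \eqref{simple}.
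\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K\subseteq M$ be compact. It meets finitely many components $M_i$ of $M$, and $\D_K(M)$ is the product of the topological groups $\D_{K\cap M_i}(M_i)$. We may therefore assume that $M$ is connected.

Take $B$ and $t$ from Lemma \ref{key}. Convergence in $\D(N)$ implies pointwise convergence, so by that lemma the set
\[
X=\{(f,\Phi([f,t])) : f\in\D_B(M)\}
\]
is closed in the Polish space $\D_B(M)\times\D(N)$. Choose a countable dense set $Q\subset\Dc(M)$ and consider the subset
\[
S=\{([f,t],\Phi([f,t])) : f\in\D_B(M)\}\cup\{(q,\Phi(q)) : q\in Q\}
\]
of the Polish group $\D(M)\times\D(N)$. It is the union of a continuous image of $X$ and a countable set, so it is analytic. The subgroup
\[
\Gamma=\bigcup_{k\geq 1}(S\cup S^{-1})^k
\]
that it generates is then analytic too.

The graph of $\Phi$ is a subgroup containing $S$, so it contains $\Gamma$. By Lemma \ref{generate}, $\Gamma$ projects onto $\Dc(M)$. Hence $\Gamma$ is the whole graph of $\Phi$. Intersecting it with the closed set $\D_K(M)\times\D(N)$, we see that $\Phi:\D_K(M)\to\D(N)$ has analytic graph. By Theorem \ref{graph}, it is continuous.
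\end{proof}

\begin{remark}
The theorem remains true if the isotopies in the definition of $\Dc$ are not required to have compact support. On $N$ we used only that each $\Phi(f)$ is compactly supported. On $M$, the change replaces $\D_K(M)$ by a group containing it as an open subgroup (see Subsection \ref{notation}).
\end{remark}

\section{Questions and remarks}\label{remarks}

\subsection{Lower regularity}

Define $\Dc^r(M)$ and $\D^r_K(M)$ as before, using $C^r$ diffeomorphisms and the weak $C^r$ topology.

\begin{proof}[Proof of Theorem \ref{finite}]
The facts in Subsection \ref{notation} hold in every regularity at least $1$, and Lemma \ref{norm} involves only first derivatives. In the proof of Lemma \ref{bound}, impose the bound $4^{-n}$ on the derivatives of orders $0,\dots,\min(n,r)$, so that $F_A\in\Dc^r(M)$. In Lemma \ref{generate}, replace \eqref{simple} for finite $r$ by Mather's theorem that $\Dc^r(M)$ is simple when $M$ is connected and $r\neq\dim(M)+1$ \cite{Ma,E}. The remaining arguments do not refer to regularity.
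\end{proof}

The hypothesis $r\neq\dim(M)+1$ is used only through simplicity. The conclusion holds in the exceptional regularity as well, for any $M$ such that $\Dc^{\dim(M)+1}(M)$ is simple.

\subsection{Other targets}

Mann \cite{M} proved that every homomorphism from the homeomorphism group of a compact manifold to a separable topological group is continuous. Does the same hold for $\Dc(M)$ when $M$ is closed? Our argument does not decide this. The proof of Lemma \ref{bound} works for any neighborhood of the identity in a separable group, but $B$ and $t$ depend on the neighborhood. For the target $\Dc(N)$, it is Lemma \ref{norm}(ii) that makes a single neighborhood sufficient.

\begin{thebibliography}{99}

\bibitem{B} A. Banyaga, \emph{The structure of classical diffeomorphism groups}, Kluwer, Dordrecht, 1997.

\bibitem{CM1} L. Chen and K. Mann, \emph{Structure theorems for actions of homeomorphism groups}, Duke Math. J. 172 (2023); arXiv:1902.05117.

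\bibitem{CM2} L. Chen and K. Mann, \emph{There are no exotic actions of diffeomorphism groups on 1-manifolds}, arXiv:2003.07452.

\bibitem{E} D. B. A. Epstein, \emph{The simplicity of certain groups of homeomorphisms}, Compositio Math. 22 (1970), 165--173.

\bibitem{H} S. Hurtado, \emph{Continuity of discrete homomorphisms of diffeomorphism groups}, Geom. Topol. 19 (2015), 2117--2154; arXiv:1307.4447.

\bibitem{Ka} R. R. Kallman, \emph{Uniqueness results for homeomorphism groups}, Trans. Amer. Math. Soc. 295 (1986), 389--396.

\bibitem{K} A. S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics 156, Springer, New York, 1995.

\bibitem{M} K. Mann, \emph{Automatic continuity for homeomorphism groups and applications}, Geom. Topol. 20 (2016), 3033--3056; arXiv:1501.02688.

\bibitem{Ma} J. N. Mather, \emph{Commutators of diffeomorphisms}, I and II, Comment. Math. Helv. 49 (1974), 512--528, and 50 (1975), 33--40.

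\bibitem{Mil} E. Militon, \emph{\'El\'ements de distorsion de $\mathrm{Diff}_0^\infty(M)$}, Bull. Soc. Math. France 141 (2013), 35--46.

\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, New York, 1955.

\bibitem{R} C. Rosendal, \emph{Automatic continuity in homeomorphism groups of compact 2-manifolds}, Israel J. Math. 166 (2008), 349--367.

\bibitem{RS} C. Rosendal and S. Solecki, \emph{Automatic continuity of homomorphisms and fixed points on metric compacta}, Israel J. Math. 162 (2007), 349--371.

\bibitem{RSu} C. Rosendal and L. C. Suarez, \emph{Aspects of automatic continuity}, arXiv:2406.12143.

\bibitem{T} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974), 304--307.

\end{thebibliography}

\end{document}
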